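# Torsion crystalline representations and the étale cohomology of smooth projective schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$, let $K$ be a finite unramified extension of $\mathbb Q_p$, and let $r\ge 0$ be arbitrary. We prove that a finite Galois module is torsion crystalline with Hodge–Tate weights in $[0,r]$ if and only if it is a subquotient of the degree $r$ étale cohomology of a smooth projective $\mathcal O_K$-scheme. Hence the crystalline representations with weights in $[0,r]$ are exactly the $p$-adic limits of such subquotients. This extends to all weights a theorem of Raynaud, Breuil and Kisin for $r=1$.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$ with ramification index $e$ and absolute Galois group $G_K$. We normalize Hodge–Tate weights so that the cyclotomic character has weight $-1$. A finite $\mathbb Z_p[G_K]$-module is *torsion crystalline with weights in $[0,r]$* if it is a quotient of a stable lattice in a crystalline representation with weights in $[0,r]$.

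A basic aim of integral $p$-adic Hodge theory is to determine which Galois modules occur in $\mathrm H^r_{\text{ét}}(X_{\bar K},\mathbb Z/p^n)$ when $X$ is smooth and proper over $\mathcal O_K$. Comparison theorems give necessary conditions. Fontaine–Messing [FM] and Kato [Ka] treated $e=1$ and $r\le p-2$, and Caruso [Ca] and Li–Liu [LL] treated $er<p-1$. Li and Liu show that their comparison depends on the absence of $u$-torsion in prismatic cohomology, and they leave the range $er>p-1$ open. Emerton and Gee [EG] embed some constituents of mod $p$ cohomology in reductions of crystalline lattices with the expected weights.

Sufficient conditions are of a different nature, since one has to construct varieties. The model is the following result.

**Theorem 1.1** ([BBM, Théorème 3.1.1], [Br], [Ki]). *Let $p>2$. Every torsion crystalline representation with weights in $[0,1]$ is a subquotient of $\mathrm H^1_{\text{ét}}(A_{\bar K},\mathbb Z_p)$ for an abelian scheme $A$ over $\mathcal O_K$.*

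Its proof uses finite flat group schemes, which have no analogue in higher weight. Moreover, for $r\ge2$ Griffiths transversality confines a geometric family to a small part of the period domain. Our main result is that the statement nevertheless holds in every degree.

**Theorem 1.2.** *Let $p\ge5$, let $K/\mathbb Q_p$ be finite and unramified, and let $r\ge0$. For a finite $\mathbb Z_p[G_K]$-module $T$ the following are equivalent.*

1. *$T$ is torsion crystalline with weights in $[0,r]$.*
2. *$T$ is a subquotient of $\mathrm H^r_{\text{ét}}(\mathfrak X_{\bar\eta},\mathbb Z/p^n)$ for some $n$ and some smooth proper formal $\mathcal O_K$-scheme $\mathfrak X$.*
3. *$T$ is a subquotient of $\mathrm H^r_{\text{ét}}(X_{\bar K},\mathbb Z_p)/\mathrm{torsion}$ for some smooth projective $\mathcal O_K$-scheme $X$ of pure relative dimension $r$.*

Liu [Liu] proved that a lattice $\Lambda$ is crystalline with weights in $[0,r]$ as soon as every $\Lambda/p^n$ satisfies (1). We therefore obtain a description of crystalline representations which uses no period ring.

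**Corollary 1.3.** *With $p$ and $K$ as in Theorem 1.2, let $\Lambda$ be a stable lattice in a $p$-adic representation $V$ of $G_K$. Then $V$ is crystalline with weights in $[0,r]$ if and only if, for every $n$, the module $\Lambda/p^n$ is a subquotient of $\mathrm H^r_{\text{ét}}(X_{\bar K},\mathbb Z_p)$ for some smooth projective $X/\mathcal O_K$ depending on $n$.*

**Remark 1.4.**

1. No relation between $r$ and $p$ is assumed.
2. The limit in Corollary 1.3 is necessary, because the Frobenius eigenvalues of a geometric representation are Weil numbers.
3. We do not treat ramified $K$ or $p\le3$. We also do not claim that $T$ is a submodule or a direct summand of cohomology.

The main implication is (1)⇒(3), and its proof has two independent parts. Call a crystalline representation *triangular* if it has a full invariant flag after finite extension of the coefficients and restriction to a finite unramified extension. The first part is integral.

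**Theorem 1.5** (see Lemma 2.2 and Theorem 3.8). *A representation of $G_{\mathbb Q_p}$ satisfying (1) or (2) is a subquotient of a lattice in a triangular representation with weights in $[0,r]$.*

We prove this on the stack $\mathbb Z_p^{\mathrm{Syn}}$ of Drinfeld and Bhatt–Lurie. For $r\ge p$ there are obstructions in $\mathrm H^2$, and we show that they can be killed without leaving the interval $[0,r]$. The second part is geometric.

**Theorem 1.6** (see Lemma 2.1 and Theorem 5.2). *Let $p\ge5$. Every finite quotient of a lattice in a triangular representation of $G_{\mathbb Q_p}$ with weights in $[0,r]$ satisfies (3).*

Griffiths transversality is overcome as follows. Take a family whose central fibre has cohomology a sum of characters. An element of the completed group ring acts on the deformations of this representation by a matrix of power series in the period coordinates. A grading argument shows that these series are polynomial in the coordinates belonging to any single embedding of $K$. So if they vanish on the family, they vanish on the Zariski closure of its periods, and that closure is controlled by complex monodromy. This use of monodromy is borrowed from Lawrence–Venkatesh [LV, §3]. The phenomenon resembles Osgood's example of an analytic germ that lies in no formal hypersurface although its dimension is too small.

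In §2 we state the results that we use. Theorem 1.5 is proved in §3. In §4 we construct a family with large monodromy whose central fibre contains all the characters we need. The density argument and the proof of Theorem 1.2 occupy §5.

## 2. Preliminaries

### 2.1. The annihilator of geometric representations

Let $I$ be the inertia group of $\mathbb Q_p$. It is also the inertia group of every unramified extension. Let
$$\mathfrak a_r\subset\mathbb Z_p[\![I]\!]$$
be the ideal of elements that kill $\mathrm H^r_{\text{ét}}(X_{\bar K},\mathbb Q_p)$ for every finite unramified $K/\mathbb Q_p$ and every smooth projective $X/\mathcal O_K$ of pure relative dimension $r$.

**Lemma 2.1.** *A finite $\mathbb Z_p[G_{\mathbb Q_p}]$-module $T$ killed by $\mathfrak a_r$ satisfies condition (3) of Theorem 1.2.*

*Proof.* Each $X$ above is also smooth and projective over $\mathbb Z_p$, and regarding it so induces its cohomology to $G_{\mathbb Q_p}$. Hence $\mathfrak a_r$ is the intersection of the annihilators $\mathfrak a_X$ of $\Lambda_X=\mathrm H^r_{\text{ét}}(X_{\bar{\mathbb Q}_p},\mathbb Z_p)/\mathrm{torsion}$, for $X$ over $\mathbb Z_p$. Disjoint unions make this a directed family of closed ideals. The annihilator of $T$ is open, so by compactness it contains some $\mathfrak a_X$.

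The left module $\mathbb Z_p[\![I]\!]/\mathfrak a_X$ embeds in a sum of copies of $\Lambda_X$. After replacing $X$ by a union of copies, $T|_I$ is therefore a subquotient of $\Lambda_X$, and hence of some $\Lambda_X/p^n$. Choose a finite unramified $K$ such that $G_K$ and $I$ have the same image in $\mathrm{Aut}(T)\times\mathrm{Aut}(\Lambda_X/p^n)$. Then $T|_{G_K}$ is a subquotient of $\Lambda_X$. Since $T\subset\mathrm{Ind}(T|_{G_K})$, the $\mathbb Z_p$-scheme $X\otimes\mathcal O_K$ works. ∎

### 2.2. Families of crystalline representations

Write $V(D,\mathrm{Fil})$ for the representation attached to an admissible filtered $\varphi$-module. Let $K/\mathbb Q_p$ be finite and unramified.

**(P1)** ([BO], [LV, §3].) Consider a smooth projective family over a smooth $\mathcal O_K$-scheme $S$, and let $s_0\in S(\mathcal O_K)$. Let $D$ be the $r$-th rational crystalline cohomology of the reduction of $X_{s_0}$. For $s\in S(\mathcal O_K)$ near $s_0$ we have $\mathrm H^r_{\text{ét}}(X_{s,\bar K},\mathbb Q_p)=V(D,\Phi(s))$. The period map $\Phi$ is given by the convergent power series obtained by trivializing the Gauss–Manin connection at $s_0$.

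**(P2)** ([He].) Given a family of filtered $\varphi$-modules over $K$ with coefficients in a reduced rigid space, every weakly admissible classical point has an affinoid neighbourhood on which the family is $D_{\mathrm{cris}}$ of a continuous family of representations of $G_K$.

**(P3)** ([Ha].) Let $D$ be an isocrystal over $\breve{\mathbb Q}_p$. An open subspace of the flag variety, containing all admissible classical points, carries a $\mathbb Q_p$-local system with fibres $V(D,\mathrm{Fil})$.

Such a local system has a lattice near any classical point, and finite étale covers are locally constant on rational points by Krasner's lemma. So (P3) has the following consequence: if admissible $\breve{\mathbb Q}_p$-rational filtrations $\mathrm{Fil}_m$ converge to an admissible $\mathrm{Fil}$, and $\mathfrak a_r$ kills every $V(D,\mathrm{Fil}_m)$, then $\mathfrak a_r$ kills $V(D,\mathrm{Fil})$.

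### 2.3. Coherent $F$-gauges

We use the following facts from [Bh, §5.5 and Chapter 6]; see also [Pe, §§1–2].

**(S1)** The formal stack $\mathcal S=\mathbb Z_p^{\mathrm{Syn}}$ is obtained from $\mathcal N=\mathbb Z_p^{\mathcal N}$ by identifying two disjoint open copies $j_{\mathrm{dR}}$ and $j_{\mathrm{HT}}$ of the prismatization of $\mathbb Z_p$. The Breuil–Kisin prism gives a flat cover of $\mathcal N$ by the Rees stack of the regular graded ring
$$\mathcal R=\mathbb Z_p[\![u]\!][t,v]/(tv-E),\qquad E=u-p,\quad \deg t=-1,\quad\deg v=1 .$$
Thus there is a faithful exact functor $M\mapsto M_\bullet$ from coherent sheaves on $\mathcal S$ to finite graded $\mathcal R$-modules. The sheaf $M$ is a vector bundle if and only if $M_\bullet$ is free. In that case we call the degrees of a homogeneous basis the *weights* of $M$. The twist $\mathcal O\{-j\}$ has weight $j$.

**(S2)** There is an exact étale realization $M\mapsto T(M)$. For a vector bundle $L$, the module $T(L)$ is a crystalline lattice with the same weights. Every crystalline lattice equals $T(M)$ for a reflexive $M$. Here $M_j=\varphi^*\mathfrak M\cap\varphi^{-1}(E^j\mathfrak M)$, where $\mathfrak M$ is the Breuil–Kisin module of the lattice.

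**(S3)** For $\mathfrak X$ smooth and proper over $\mathbb Z_p$, there is a coherent $M$ with $T(M)=\mathrm H^r_{\text{ét}}(\mathfrak X_{\bar\eta},\mathbb Z/p^n)$. The module $M_j$ is the $r$-th cohomology of the $j$-th step of the Nygaard filtration on Frobenius-twisted Breuil–Kisin cohomology, derived modulo $p^n$. The map $t$ is induced by inclusion and $v$ by multiplication by $E$.

**(S4)** There is a section $v_1$ of $\mathcal O\{p-1\}/p$, equal to $tv^p$ up to a unit in $\mathcal R/p$. For coherent $M,M'$ killed by $p$,
$$\varinjlim_{v_1}\mathrm{Hom}\big(M,M'\{n(p-1)\}\big)=\mathrm{Hom}_{G_{\mathbb Q_p}}\big(T(M),T(M')\big).$$

**(S5)** For $q=p^f$, the stack $\mathcal S_q=W(\mathbb F_q)^{\mathrm{Syn}}\otimes_{\mathbb Z_p}W(\mathbb F_q)$ consists of $f$ copies of $\mathcal N\otimes W(\mathbb F_q)$, glued cyclically. The map $\pi\colon\mathcal S_q\to\mathcal S$ is finite étale. Sheaves on $\mathcal S_q$ realize to $W(\mathbb F_q)$-linear representations of the Galois group of $W(\mathbb F_q)[1/p]$, and $\pi_*$ realizes to induction. Facts (S2) and (S4) hold on $\mathcal S_q$ as well.

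Let $\mathcal C_r$ be the category of coherent $M$ such that $t\colon M_j\to M_{j-1}$ is bijective for $j\le0$ and $v\colon M_j\to M_{j+1}$ is bijective for $j\ge r$. It is closed under kernels, cokernels and extensions. A vector bundle lies in $\mathcal C_r$ if and only if its weights lie in $[0,r]$.

**Lemma 2.2.** *Let $K=\mathbb Q_p$. If $T$ satisfies (1) or (2) of Theorem 1.2, then $T$ is a subquotient of $T(M)$ for some $M\in\mathcal C_r$ killed by a power of $p$.*

*Proof.* In case (1), the Breuil–Kisin module of the lattice is effective of height at most $r$ [Ki]. So the sheaf of (S2) and its reductions modulo $p^n$ lie in $\mathcal C_r$.

In case (2) take $M$ as in (S3). The condition on $t$ is clear. By [LL, Lemma 7.8(2)], multiplication by $E$ from the $j$-th to the $(j+1)$-st Nygaard step is an isomorphism on $\mathrm H^l$ for $l\le j$, also modulo $p^n$. This is the condition on $v$. ∎

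### 2.4. The reduced locus

Let $\mathcal S_{\mathrm{red}}$ and $\mathcal N_{\mathrm{red}}$ be the vanishing loci of $(p,v_1)$. The following description is due to Drinfeld and Bhatt–Lurie; see [Dr], [Bh, §§6.2 and 6.5] and [TVX].

The stack $\mathcal N_{\mathrm{red}}$ is the union of two closed substacks $\mathcal N_{\mathrm{dR}}$ and $\mathcal N_{\mathrm{HT}}$, glued along their intersection $\mathcal N_{\mathrm{Hod}}$. Their ideals in $\mathcal R/p$ are $(v^p)$ and $(t)$ respectively. The complements of $\mathcal N_{\mathrm{Hod}}$ in the two components are copies of one stack $Z$, and identifying them gives $\mathcal S_{\mathrm{red}}$.

**(R1)** A coherent sheaf on $Z$ is a finite $\mathbb F_p$-vector space $V$ with an operator $\Theta$ such that $\Theta^p-\Theta$ is nilpotent. Its cohomology is $[V\xrightarrow{\Theta}V]$. A coherent sheaf on $\mathcal N_{\mathrm{Hod}}$ is a finite graded vector space with an operator $\Theta$ of degree $-p$. Its cohomology is $[\mathrm{gr}^0\xrightarrow{\Theta}\mathrm{gr}^{-p}]$.

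**(R2)** A coherent sheaf on $\mathcal N_{\mathrm{dR}}$ is a finite graded $\mathbb F_p[t]$-module $F^\bullet$ with a linear operator $\Theta$ of degree $-p$, satisfying the condition of (R1) at $t=1$. Its cohomology is $[F^0\xrightarrow{\Theta}F^{-p}]$. Restriction to $Z$ is $t=1$, and restriction to $\mathcal N_{\mathrm{Hod}}$ is $t=0$. Vector bundles are thus filtered spaces with $\Theta\,\mathrm{Fil}^i\subset\mathrm{Fil}^{i-p}$.

**(R3)** A coherent sheaf on $\mathcal N_{\mathrm{HT}}$ is a finite graded $\mathbb F_p[v]$-module $C_\bullet$ with an operator $\nabla$ of degree $-1$ such that $\nabla v-v\nabla=1$. Its cohomology is $[C_0\xrightarrow{\nabla}C_{-1}]$. It restricts to $(C[1/v]_0,\,v\nabla)$ on $Z$ and to $(C/v,\,\pm\nabla^p)$ on $\mathcal N_{\mathrm{Hod}}$.

The operators obey the Leibniz rule on tensor products. For a coherent sheaf $N$ on $\mathcal S$, write $V_N$ and $\mathrm{gr}\,N$ for its underived restrictions to $Z$ and $\mathcal N_{\mathrm{Hod}}$. Let $\mathrm{Fil}^iV_N$ be the image of $F^i$. As a graded space, $\mathrm{gr}\,N=N_\bullet/(p,t,v)$. In particular $\mathrm{Fil}^0V_N=V_N$ for $N\in\mathcal C_r$.

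## 3. Triangular covers of torsion $F$-gauges

### 3.1. A vanishing criterion

**Lemma 3.1.** *Let $N$ be a coherent sheaf on $\mathcal S$ such that*
$$V_N=\mathrm{Fil}^{1-p}V_N+(\Theta-c)V_N\quad\text{for all }c\in\mathbb F_p. \tag{$*$}$$
*Then $\mathrm H^2(\mathcal S,N)=0$, and $\mathrm H^1(\mathcal S,N)\to\mathrm H^1(\mathcal N_{\mathrm{Hod}},\mathrm{gr}\,N)$ is surjective. Moreover $(*)$ passes to quotients and to the twists $N\{-n\}$ with $n\ge0$.*

*Proof.* The last assertion holds because such a twist raises the filtration and shifts $\Theta$ by a scalar.

Suppose first that $N$ is a sheaf on $\mathcal S_{\mathrm{red}}$. Then
$$\mathrm R\Gamma(\mathcal S_{\mathrm{red}},N)=\mathrm{fib}\Big(\mathrm R\Gamma(\mathcal N_{\mathrm{red}},N)\xrightarrow{j_{\mathrm{dR}}^*-j_{\mathrm{HT}}^*}\mathrm R\Gamma(Z,N)\Big).$$
Let $\mathcal I$ be the ideal of $\mathcal N_{\mathrm{HT}}$ in $\mathcal N_{\mathrm{red}}$. It is the line bundle $t\mathcal O$ on $\mathcal N_{\mathrm{dR}}$. Using $\mathcal I$, every coherent sheaf on $\mathcal N_{\mathrm{red}}$ is an extension of sheaves on the two components. So it has finite cohomology, concentrated in degrees $0$ and $1$. It follows that $\mathrm H^1(\mathcal N_{\mathrm{red}},N)$ surjects onto $\mathrm H^1(\mathcal N_{\mathrm{Hod}},\mathrm{gr}\,N)$, and that $\mathrm H^2(\mathcal S_{\mathrm{red}},N)$ is the cokernel of $\mathrm H^1(\mathcal N_{\mathrm{red}},N)\to V_N/\Theta V_N$.

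Consider the classes in $\mathrm H^1(\mathcal N_{\mathrm{red}},N)$ that come from
$$\mathrm H^1(\mathcal N_{\mathrm{dR}},\mathcal I\otimes N)=F^{1-p}/\Theta F^1.$$
They vanish on $\mathcal N_{\mathrm{HT}}$, and by $(*)$ they surject onto $V_N/\Theta V_N$ under $j_{\mathrm{dR}}^*$. Hence $\mathrm H^2=0$. Also, any class on $\mathcal N_{\mathrm{red}}$ can be corrected by one of them so that it descends to $\mathcal S_{\mathrm{red}}$, and this does not change its restriction to $\mathcal N_{\mathrm{Hod}}$.

In general, the graded pieces of the $(p,v_1)$-adic filtration on $N$ are quotients of sums of sheaves $N\{-n(p-1)\}$, so they satisfy $(*)$. Their cohomology is finite, so we may pass to the limit. We get $\mathrm H^2(N)=0$ and $\mathrm H^2((p,v_1)N)=0$. The second vanishing shows that $\mathrm H^1(\mathcal S,N)$ surjects onto $\mathrm H^1(\mathcal S_{\mathrm{red}},N/(p,v_1))$. ∎

Call a vector bundle $L$ on $\mathcal S$ or $\mathcal S_{\mathrm{red}}$ *$\Theta$-injective* if $\Theta\colon\mathrm{gr}^iL\to\mathrm{gr}^{i-p}L$ is injective for all $i\ge p$.

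**Lemma 3.2.** *Let $L$ be a vector bundle with weights in $[0,r]$ and let $N$ be coherent, both on $\mathcal S$ or both on $\mathcal S_{\mathrm{red}}$. Then $L^\vee\otimes N$ satisfies $(*)$ in each of the following cases:*

1. *$L$ is $\Theta$-injective and $\mathrm{Fil}^0V_N=V_N$;*
2. *$V_N$ is generated under $\Theta$ by $\mathrm{Fil}^{r-p+1}V_N$.*

*Proof.* By the trace pairing, we must show that a linear map $h\colon V_N\to V_L$ vanishes if $h\Theta=(\Theta+c)h$ and $h(\mathrm{Fil}^i)\subset\mathrm{Fil}^{i+p}$ for all $i$.

In case (1), the image of $h$ is a $\Theta$-stable subspace of $\mathrm{Fil}^pV_L$. But $\Theta$ lowers the filtration degree of a nonzero vector of $\mathrm{Fil}^pV_L$ by exactly $p$. So the image is zero.

In case (2), the kernel of $h$ is $\Theta$-stable. It contains $\mathrm{Fil}^{r-p+1}V_N$ because $\mathrm{Fil}^{r+1}V_L=0$. ∎

### 3.2. Killing the obstructions

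Call a vector bundle $L$ on $\mathcal S$ *good* if its weights lie in $[0,r]$ and $T(L)[1/p]$ is triangular. Good bundles are closed under extensions and under kernels of surjections.

For $l\ge0$, let $\Sigma_l$ be the graded space with basis $e_l,e_{l-p},e_{l-2p},\dots$, where the indices are the degrees and are nonnegative. It carries the shift operator $\nu(e_i)=e_{i-p}$, with $\nu(e_i)=0$ for $i<p$. We regard $(\Sigma_l,\nu)$ as a sheaf on $\mathcal N_{\mathrm{Hod}}$.

**Lemma 3.3.** *Let $0\le m\le r-p$, and choose $m'$ with $r-p<m'\le r$ and $m'\not\equiv m\pmod p$. There is a good bundle $Q_m$ with $\mathrm{gr}\,Q_m\cong\Sigma_m\oplus\Sigma_{m'}$, such that $V_{Q_m}$ is generated under $\Theta$ by $\mathrm{Fil}^{r-p+1}$.*

*Proof.* We first construct a bundle $\bar Q$ on $\mathcal S_{\mathrm{red}}$. Put $\Sigma=\Sigma_m\oplus\Sigma_{m'}$. On $\mathcal N_{\mathrm{HT}}$ take $\Sigma[v]$ with $\nabla=\partial_v+v^{p-1}\nu$. Since $\nabla^p\equiv-\nu$ modulo $v$, its restriction to $\mathcal N_{\mathrm{Hod}}$ is isomorphic to $\Sigma$. Its restriction $V$ to $Z$ has basis $\epsilon_i=e_i/v^i$, with
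$$\Theta\epsilon_i=-i\epsilon_i+\epsilon_{i-p}.$$
So $V$ is the sum of two Jordan blocks, with distinct eigenvalues $-m$ and $-m'$.

Filter $V$ using the following basis. Place $\epsilon_{m-pk}$ in degree $m-pk$, and place
$$f_k=(\Theta+m')^k(\epsilon_{m'}+\epsilon_m)$$
in degree $m'-pk$, for those $k\ge0$ that make the degree nonnegative. Then $\Theta\,\mathrm{Fil}^i\subset\mathrm{Fil}^{i-p}$, and the associated graded is isomorphic to $\Sigma$. This defines a bundle on $\mathcal N_{\mathrm{dR}}$, and gluing gives $\bar Q$. The vector $f_0\in\mathrm{Fil}^{r-p+1}$ generates $V$ because the two eigenvalues differ.

The bundle $\bar Q$ is $\Theta$-injective. By Lemmas 3.1 and 3.2, the obstruction groups $\mathrm H^2(\mathcal S_{\mathrm{red}},\mathcal End(\bar Q)\{-n(p-1)\})$ vanish for $n\ge0$. So $\bar Q$ lifts to a vector bundle $Q_m$ on $\mathcal S$.

It remains to prove triangularity. Let $V_{\le j}$ be the span of the $\epsilon_i$ with $i\le j$. We have $V=V_{\le j}\oplus\mathrm{Fil}^{j+1}$, since this holds on the first Jordan block and on the quotient by it. Hence $V_{\le j}$ and $\Sigma_{\le j}[v]$ glue to a subbundle $\bar Q_{\le j}$ with weights $\le j$, and the quotient has weights $>j$. These subbundles form a full flag.

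A bundle on $\mathcal S_{\mathrm{red}}$ with strictly positive weights has no cohomology. Indeed, its complexes on $\mathcal N_{\mathrm{HT}}$ and $\mathcal N_{\mathrm{Hod}}$ are zero, and those on $\mathcal N_{\mathrm{dR}}$ and $Z$ coincide. The obstructions to lifting $\bar Q_{\le j}$ inside $Q_m$ lie in $\mathrm H^1$ of the bundles $\mathcal Hom(\bar Q_{\le j},\bar Q/\bar Q_{\le j})\{-n(p-1)\}$, so they vanish. Applying this successively to the quotients, we see that $Q_m$ is an iterated extension of line bundles. ∎

**Proposition 3.4.** *Every good bundle $L$ is a quotient of a good $\Theta$-injective bundle.*

*Proof.* A minimal set of homogeneous generators of $\mathrm{gr}\,L$ under $\Theta$ gives an exact sequence
$$0\to F'\to F\to\mathrm{gr}\,L\to0$$
on $\mathcal N_{\mathrm{Hod}}$. Here $F$ is a sum of modules $\Sigma_l$ with $l\le r$, and $F'\subset\Theta F$. So $F'$ lives in degrees $[0,r-p]$, and $\Theta$ is injective on it in degrees $\ge p$. Hence $F'=\bigoplus_i\Sigma_{m_i}$ with $m_i\le r-p$.

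Put $Q=\bigoplus_iQ_{m_i}$ and push the sequence out along $F'\subset\mathrm{gr}\,Q$. By Lemmas 3.1 and 3.2(2), its class lifts to an extension $0\to Q\to L'\to L\to0$ on $\mathcal S$. The bundle $L'$ is good. It is $\Theta$-injective because $\mathrm{gr}\,L'\cong F\oplus\bigoplus_i\Sigma_{m_i'}$. ∎

### 3.3. Dévissage

Say that $M\in\mathcal C_r$ is *covered* if it is a quotient of a good bundle.

**Lemma 3.5.** *An extension of covered sheaves is covered.*

*Proof.* Let $0\to M_1\to M\to M_2\to0$ be exact. Choose good covers $L_i\to M_i$ with $L_2$ $\Theta$-injective. The kernel $N$ of $L_1\to M_1$ lies in $\mathcal C_r$, so $\mathrm{Ext}^2(L_2,N)=0$ by Lemmas 3.1 and 3.2(1). Hence the pullback of the extension class to $\mathrm{Ext}^1(L_2,M_1)$ lifts to $\mathrm{Ext}^1(L_2,L_1)$. The resulting good bundle surjects onto $M$. ∎

**Lemma 3.6.** *Let $\mathcal L$ be a line bundle on $\mathcal S_q\otimes\mathbb F_p$ such that $\pi_*\mathcal L$ has weights in $[0,r]$. Then $\pi_*\mathcal L$ is covered.*

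*Proof.* Lemma 3.1, applied to $\pi_*\mathcal O/p$, gives $\mathrm H^2(\mathcal S_q,\mathcal O/p)=0$. So $\mathcal L$ lifts to a line bundle on $\mathcal S_q$. The direct image of the lift is good, since its realization is induced from a character of an unramified extension. ∎

Let $k(j)$ be the restriction of $\mathcal O\{-j\}$ to $\mathcal N_{\mathrm{Hod}}$. Its $\mathcal R$-module is $\mathcal R/(p,t,v^p)$, placed in degrees $j,\dots,j+p-1$. A coherent sheaf supported on $\mathcal N_{\mathrm{Hod}}$ is an iterated extension of sheaves $k(j)$. It lies in $\mathcal C_r$ exactly when its $\mathcal R$-module is concentrated in degrees $[1,r-1]$. This happens exactly when all these $j$ satisfy $1\le j\le r-p$.

**Lemma 3.7.** *Let $M$ be covered and let $1\le j\le r-p$. The kernel of any surjection $M\to k(j)$ is covered.*

*Proof.* We first treat $J=\ker(\mathcal O\{-j\}\to k(j))$. The stack $\mathcal S_{p^2}$ is made of two copies of $\mathcal N\otimes W(\mathbb F_{p^2})$. The component $\mathcal N_{\mathrm{HT}}$ of the first copy and the component $\mathcal N_{\mathrm{dR}}$ of the second glue to a Cartier divisor on $\mathcal S_{p^2}\otimes\mathbb F_p$. Let $\mathcal L$ be its ideal sheaf. The trace maps $\pi_*\mathcal L$ onto the ideal $(t,v^p)$ of $\mathcal N_{\mathrm{Hod}}$.

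The weights of $\pi_*\mathcal L\{-j\}$ are $j-1$ and $j+p$, which lie in $[0,r]$. So $J/p\mathcal O\{-j\}$ is covered by Lemma 3.6, and $J$ is covered by Lemma 3.5.

In general we may assume that $M$ is good. The fibre product $M\times_{k(j)}\mathcal O\{-j\}$ is an extension of $M$ by $J$, so it has a good cover $L$. The map $L\to\mathcal O\{-j\}$ is surjective, so its kernel $L'$ is good. Now $\ker(L\to k(j))$ is an extension of $J$ by $L'$, hence is covered. It surjects onto $\ker(M\to k(j))$. ∎

**Theorem 3.8.** *If $M\in\mathcal C_r$ is killed by a power of $p$, then $T(M)$ is a quotient of $T(L)$ for a good bundle $L$.*

*Proof.* We use the following observation repeatedly. If $M''$ is a quotient of an object of $\mathcal C_r$, and $t$ and $v$ are injective on $M''_\bullet$, then $M''$ lies in $\mathcal C_r$, and so does the kernel.

Divide $M$ by its largest subsheaf supported on $\mathcal S_{\mathrm{red}}$, which is its $u$-power torsion. This does not change $T(M)$, and it makes $t$ and $v$ injective. We show that $M$ is now covered. By Lemma 3.5 and the sequence $0\to M[p]\to M\to pM\to0$, we may assume $pM=0$. Then $M_\bullet$ is torsion free over $\mathcal R/p$.

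Choose $q$ so that $T(\pi^*M)$ has a full invariant flag. The trace $\pi_*\pi^*M\to M$ is surjective, so it suffices to cover $\pi_*\pi^*M\in\mathcal C_r$.

Every $\mathbb F_q^\times$-valued character of the Galois group of $W(\mathbb F_q)[1/p]$ has a crystalline lift with values in $W(\mathbb F_q)^\times$. So it is realized by a line bundle on $\mathcal S_q\otimes\mathbb F_p$. By (S4), a quotient character of $T(\pi^*M)$ is then realized by a map from $\pi^*M$ to a line bundle. By induction on the rank, $\pi^*M$ has a filtration whose graded pieces $\mathcal J$ are torsion free of rank one. Each $\pi_*\mathcal J$ lies in $\mathcal C_r$, and it suffices to cover it.

The graded local ring $\mathcal R/p$ is regular of dimension two. Hence the double dual $\mathcal L$ of $\mathcal J$ over $\mathcal O/p$ is a line bundle, and $\pi_*(\mathcal L/\mathcal J)$ is supported on $\mathcal N_{\mathrm{Hod}}$. For $n\gg0$ we get
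$$(\pi_*\mathcal L)_{-n}=(\pi_*\mathcal J)_{-n}=t^n(\pi_*\mathcal J)_0\subset t^n(\pi_*\mathcal L)_0 .$$
So the weights of $\pi_*\mathcal L$ are $\ge0$. The same argument with $v$ shows that they are $\le r$. Thus $\pi_*\mathcal L$ is covered by Lemma 3.6. The quotient $\pi_*(\mathcal L/\mathcal J)$ lies in $\mathcal C_r$, so repeated use of Lemma 3.7 shows that $\pi_*\mathcal J$ is covered. ∎

## 4. A family with large monodromy

From now on $p\ge5$ and $r\ge1$. A product of $r$ curves contains all the characters we need, but it deforms only as a product. We therefore pass to a quotient which has more deformations.

### 4.1. The construction

Fix $d\ge2$ prime to $p$, and put $N=4d$. On $(\mathbb P^1)^r$ let $\mathcal L_i$ be the pullback of $\mathcal O(d)$ from the $i$-th factor, and set $\mathcal L_0=\mathcal L_{r+1}=\mathcal O$. Take sections
$$A_i,B_i\in\mathrm H^0(\mathcal L_i^2)\quad(1\le i\le r),\qquad h_i\in\mathrm H^0(\mathcal L_i\otimes\mathcal L_{i+1})\quad(1\le i<r),$$
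and put $B_0=A_{r+1}=1$ and $h_0=h_r=0$.

For $0\le i\le r$ consider the $\mathbb P^1$-bundle with homogeneous coordinates $(a_i:b_i)$, where $b_i/a_i$ is a coordinate on $\mathcal L_i\otimes\mathcal L_{i+1}^{-1}$. In the fibre product of these $r+1$ bundles, define $X$ by
$$B_ia_i^2+h_ia_ib_i-A_{i+1}b_i^2=0\qquad(0\le i\le r).$$
Let $S$ be the open subscheme of the affine space of coefficients over $\mathbb Z_p$ on which $X$ is smooth of relative dimension $r$.

**Lemma 4.1.** *If all $h_i$ vanish and all the binary forms $A_iB_i$ are separable, then $X$ is smooth of dimension $r$.*

*Proof.* Consider a linear relation among the differentials of the equations at a point of $X$. The $i$-th equation has nonzero derivative along its own $\mathbb P^1$ unless $B_ia_i=A_{i+1}b_i=0$. So only equations with this property can occur in the relation. For such an equation the differential is $a_i^2\,dB_i-b_i^2\,dA_{i+1}$.

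If $a_i\ne0$, then $B_i=0$ and the first term is a nonzero multiple of $dx_i$. If $b_i\neq0$, then $A_{i+1}=0$ and the second term is a nonzero multiple of $dx_{i+1}$. Since $A_j$ and $B_j$ have no common zero, each $dx_j$ occurs in at most one of these differentials. So the relation is trivial. ∎

In this situation let $C_i$ be the smooth curve $y_i^2=A_i$, $z_i^2=B_i$. Let $Y$ be the blow-up of $\prod C_i$ along the centres $\{z_i=y_{i+1}=0\}$ for $1\le i<r$. Consecutive centres are disjoint, and the others meet transversally.

With the convention $z_0=y_{r+1}=1$, the equations $z_ia_i=y_{i+1}b_i$ define a finite surjection $Y\to X$. It identifies $X$ with $Y/\Delta$, where $\Delta\cong(\mathbb Z/2)^{r-1}$ is generated by the simultaneous sign changes of the pairs $(z_i,y_{i+1})$.

Let $P_i\subset\mathrm H^1(C_i)$ be the first cohomology of the curve $w_i^2=A_iB_i$, where $w_i=y_iz_i$. Then
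$$P=P_1\otimes\dots\otimes P_r$$
is $\Delta$-invariant. So it is a direct summand of $\mathrm H^r(X)$, cut out by correspondences in every cohomology theory. We give $P$ the tensor product of the symplectic forms.

Our base point $s_0\in S(\mathbb Z_p)$ is
$$A_i=x_i^{2d}-1,\qquad B_i=x_i^{2d}+1,\qquad h_i=0 .$$
Write $X_0$ for its fibre.

**Lemma 4.2.** *Over a finite unramified extension, $\mathrm H^r_{\text{ét}}(X_{0,\bar{\mathbb Q}_p},\bar{\mathbb Q}_p)$ is a direct sum of characters.*

*Proof.* The group $\mathrm H^1(C_i)$ is the sum of the first cohomology groups of $y^2=x^{2d}-1$, $z^2=x^{2d}+1$ and $w^2=x^N-1$. Each of these splits into distinct eigenlines under the roots of unity acting on $x$. The intersections of the centres are products of curves $C_j$ and finite étale $\mathbb Z_p$-schemes. The blow-up formula now gives the assertion for $Y$, and hence for $X_0$. ∎

**Lemma 4.3.** *Let $\chi_1,\dots,\chi_k$ be crystalline $\bar{\mathbb Q}_p$-valued characters of a finite unramified extension of $\mathbb Q_p$, with weights in $[0,r]$. For suitable $d$, and over a larger finite unramified extension $K$, the representation $P\otimes\bar{\mathbb Q}_p$ contains an isotropic subspace $W=\psi_1\oplus\dots\oplus\psi_k$ with $\psi_j|_I=\chi_j|_I$.*

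*Proof.* Let $K\supset\mu_N$ be unramified with Frobenius $\sigma$. Write its embeddings in $\bar{\mathbb Q}_p$ as $\tau_m=\tau_0\sigma^{-m}$. The eigenlines of $\mu_N$ on $P_i$ have the characters $\tau_0^a$, for $a\in\mathbb Z/N$ with $2a\ne0$. The holomorphic forms are $x^{a-1}dx/w$ with $0<a<N/2$.

Put $\lambda=a/N$. Since $\tau_0^a=\tau_m^{p^ma}$, the eigenline indexed by $\lambda$ has weight $1$ at $\tau_m$ if the fractional part of $p^m\lambda$ is less than $1/2$. Otherwise it has weight $0$ there.

Let $(\varepsilon_m)$ be a periodic sequence in $\{0,1\}$. Take $\lambda=\sum_{m\ge0}c_mp^{-m-1}$ with periodic nonconstant digits, where $c_m\in\{0,1\}$ if $\varepsilon_m=1$ and $c_m\in\{p-2,p-1\}$ if $\varepsilon_m=0$. Since $p\ge5$, the weight sequence of $\lambda$ is $(\varepsilon_m)$. There are infinitely many such $\lambda$, and their denominators are prime to $p$.

Now write the weight sequence of $\chi_j$ as a sum of $r$ periodic sequences in $\{0,1\}$. Choose $\lambda_{j,1},\dots,\lambda_{j,r}$ accordingly, in such a way that the numbers $\lambda_{j,1}$ and $1-\lambda_{j,1}$ are all distinct. Let $d$ be a common denominator, prime to $p$, and let $\psi_j$ be the tensor product of the corresponding eigenlines. The sum of the $\psi_j$ is direct and isotropic. Finally, crystalline characters with the same labelled weights agree on $I$. ∎

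### 4.2. Monodromy

In this subsection we work over $\mathbb C$. The *monodromy algebra* of a local system is the Lie algebra of the Zariski closure of its monodromy group. Let $\mathfrak g\subset\mathrm{End}\,\mathrm H^r(X_0,\mathbb C)$ be the monodromy algebra of our family. If $U$ carries a nondegenerate symmetric or alternating form, write $\mathfrak s(U)$ for the Lie algebra of skew-adjoint endomorphisms of $U$.

**Proposition 4.4.** *Every element of $\mathfrak s(P)$ is the restriction of an element of $\mathfrak g$ that preserves $P$.*

For $r=1$ this follows from the Zariski density of hyperelliptic monodromy in the symplectic group [AC].

Next let $r=2$. Then $X$ is the surface
$$y^2=A_1(x),\qquad B_1(x)a^2+h\,ab-A_2(x')b^2=0,\qquad z^2=B_2(x').$$
Let $H^-\subset\mathrm H^2(X)$ be the sub-local system on which the sign changes of $y$ and of $z$ both act by $-1$. Let $\mathfrak g^-$ be its monodromy algebra. At $s_0$ we have $H^-=P\oplus P^\perp$, where $P^\perp$ is the sum of $\mathrm H^1(y^2=A_1)\otimes\mathrm H^1(z^2=B_2)$ and a space spanned by combinations of exceptional curves.

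**Lemma 4.5.** *For $r=2$, the algebra $\mathfrak g^-$ contains $\mathfrak{so}(P)\oplus0$.*

*Proof.* We first show that $P$ is not stable under $\mathfrak g^-$. Take $h$ to be a small constant $\varepsilon$. The canonical bundle of $X$ is the pullback of $\mathcal O(2d-2,2d-2)$. So the residue
$$\omega_\varepsilon=\frac{dx\wedge dx'}{yz\,(2B_1a+\varepsilon)},$$
written in the chart $b=1$, is a holomorphic $2$-form. Its class lies in $H^-$, and $\omega_0=dx\wedge dx'/(2w_1w_2)$ lies in $P$.

Near an exceptional curve $\gamma$, use the coordinates $\beta=B_1(x)$ and $\alpha=A_2(x')$. The surface is $\alpha=\beta a^2+\varepsilon a$, and $\omega_\varepsilon=\rho(\beta,\alpha)\,d\beta\wedge da$ with $\rho(0,0)\ne0$. The cycle $\gamma$ deforms to the union of the two holomorphic discs
$$\{\beta=0,\ |a|\le1\},\qquad\{\alpha=0,\ 1\le|a|\le\infty\}$$
and the annulus $\{|a|=1,\ \beta=-s\varepsilon/a,\ 0\le s\le1\}$. Only the annulus contributes to the period. Hence
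$$\int_\gamma\omega_\varepsilon=\pm2\pi i\,\rho(0,0)\,\varepsilon+O(\varepsilon^2).$$

Suppose that $P$ were stable. The projector onto $P^\perp$ would then be a flat section on a finite étale cover of $S$. It has type $(0,0)$ at $s_0$, hence everywhere by the theorem of the fixed part [De, §4.1]. So the component $\omega'_\varepsilon$ of $\omega_\varepsilon$ in $P^\perp$ lies in $\mathrm{Fil}^2$, and $\omega'_0=0$. Therefore $\lim\omega'_\varepsilon/\varepsilon$ lies in $\mathrm{Fil}^2\mathrm H^2(X_0)$ and vanishes on the algebraic curve $\gamma$. Since $P$ also vanishes on $\gamma$, this contradicts the period computation.

Now vary $(A_1,B_1)$, keeping $h=0$. The monodromy algebra on $P_1\oplus\mathrm H^1(y^2=A_1)$ surjects onto the simple algebra $\mathfrak{sp}(P_1)$. The second summand has smaller dimension than $P_1$, so the monodromy algebra contains $\mathfrak{sp}(P_1)\oplus0$. The same holds for $P_2$. Thus $\mathfrak g^-$ contains $\mathfrak{sp}(P_1)\oplus\mathfrak{sp}(P_2)$, which acts irreducibly on $P$ and trivially on $P^\perp$.

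Conjugation by $-1\in\mathrm{Sp}(P_1)$ is an involution of $\mathfrak g^-$. Its $(-1)$-eigenspace lies in $P\wedge P^\perp\subset\mathfrak{so}(H^-)$. By irreducibility it equals $P\wedge U$ for a subspace $U\subset P^\perp$, and $U\ne0$ by the first part.

The algebra $\mathfrak g^-$ is semisimple [De, §4.2]. So the trace form is nondegenerate on this eigenspace, and $U$ contains a non-isotropic vector $e$. For $q,q'\in P$, the bracket $[q\wedge e,q'\wedge e]$ is a nonzero multiple of $q\wedge q'$. These elements span $\mathfrak{so}(P)$. ∎

**Lemma 4.6.** *Let $U_1,U_2,U_3$ be nondegenerate symmetric or alternating spaces of dimension at least $6$. Then $\mathfrak s(U_1\otimes U_2)\otimes1$ and $1\otimes\mathfrak s(U_2\otimes U_3)$ generate $\mathfrak s(U_1\otimes U_2\otimes U_3)$.*

*Proof.* For each space write $\mathrm{End}=E^+\oplus E^-$ for the self-adjoint and skew-adjoint parts, and let $E_0^+$ be the traceless part of $E^+$. Then
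$$[E^-,E^-]=[E^+,E^+]=E^-,\qquad[E^-,E^+]=E^+_0.$$
We must produce every $x\otimes y\otimes z$ whose three signs have product $-1$. The brackets
$$[x\otimes y_1\otimes1,\ 1\otimes y_2\otimes z]=x\otimes[y_1,y_2]\otimes z$$
give all those with $y$ traceless.

It remains to produce $x\otimes1\otimes z$ with $x$ and $z$ of opposite signs. If $x$ is scalar, this lies in the second algebra. If $x$ is traceless, it is a sum of brackets $[x_1,x_2]$ with $x_2\in E^+$ and $x_1$ of the same sign as $z$. Choose $y\in E^-$ with $\mathrm{tr}(y^2)\ne0$. Then
$$[x_1\otimes y\otimes z,\ x_2\otimes y\otimes1]=[x_1,x_2]\otimes y^2\otimes z,$$
and we may subtract the traceless part of $y^2$. ∎

*Proof of Proposition 4.4.* Fix $i<r$, and vary only $A_i,B_i,A_{i+1},B_{i+1},h_i$. Let $X'$ be the surface of Lemma 4.5 with these coefficients. Blow up
$$C_1\times\dots\times C_{i-1}\times X'\times C_{i+2}\times\dots\times C_r$$
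along the centres $\{z_j=y_{j+1}=0\}$ with $j\ne i$. These centres are smooth and transversal at $s_0$, hence on a Zariski neighbourhood of $s_0$. There $X$ is the quotient of this blow-up by the generators of $\Delta$ other than the $i$-th.

So $\mathrm H^r(X)$ contains the sub-local system $H^-\otimes\bigotimes_{j\ne i,i+1}P_j$, whose second factor is constant. By Lemma 4.5, the image in $\mathrm{End}(P)$ of the stabilizer of $P$ in $\mathfrak g$ contains $\mathfrak s(P_i\otimes P_{i+1})\otimes1$. This holds for every $i$. Since $\dim P_i=4d-2\ge6$, Lemma 4.6 and induction finish the proof. ∎

## 5. Density of geometric representations

### 5.1. One embedding at a time

Fix an isomorphism $\bar{\mathbb Q}_p\cong\mathbb C$. Let $K$ be any finite unramified extension over which
$$\mathrm H^r_{\text{ét}}(X_{0,\bar K},\bar{\mathbb Q}_p)=\bigoplus_{a\in\mathcal A}\theta_a$$
is a sum of characters. Its filtered $\varphi$-module is $D=\bigoplus_aD_a=\prod_\tau D_\tau$, where $\tau$ runs over the embeddings of $K$. Each $D_\tau$ is identified with $\mathrm H^r(X_0(\mathbb C),\mathbb C)$. So it carries the Hodge filtration $\mathrm{Fil}_\tau$ and an action of $\mathfrak g$.

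**Proposition 5.1.** *Let $R$ be a finite local $\bar{\mathbb Q}_p$-algebra, and let $\xi_\tau\in\mathfrak g\otimes\mathfrak m_R$ for each $\tau$. Then $\mathfrak a_r$ kills*
$$V\big(D\otimes R,\ (\exp(\xi_\tau)\,\mathrm{Fil}_\tau)_\tau\big).$$

The module here is admissible, being an iterated extension of copies of $D$. The proof uses only Lemma 4.2, and not the particular shape of the family.

*Proof.* Fix $\alpha\in\mathfrak a_r$. Let $e_{a,\tau}$ span the line $D_{a,\tau}$, and let $w_{a,\tau}$ be its weight. A filtration in the big cell around $\mathrm{Fil}_\tau$ has a unique adapted basis of the form
$$e_{a,\tau}+\sum_{b:\ w_{b,\tau}<w_{a,\tau}}x_{\tau,b,a}\,e_{b,\tau}.$$
Write $x_\tau$ for the set of coordinates with index $\tau$. Let $\mathcal V$ be the resulting formal family of Galois representations over $\bar{\mathbb Q}_p[\![(x_\tau)_\tau]\!]$. In a basis of $\mathcal V$, the element $\alpha$ acts by a matrix of power series $f$.

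*Step 1: each $f$ vanishes on the periods of the family.* Apply (P2) to the universal filtration over the Weil restriction of the flag variety from $K$ to $\mathbb Q_p$. On an affinoid neighbourhood of the base point, $\alpha$ acts by an analytic endomorphism. Pull it back by the period map to a small polydisc around $s_0$ in the Weil restriction of $S_K$.

By (P1), the fibres at the $\mathbb Q_p$-points of this polydisc are the representations $\mathrm H^r_{\text{ét}}(X_{s,\bar K},\mathbb Q_p)$ with $s\in S(\mathcal O_K)$. The element $\alpha$ kills all of them, so the pulled back endomorphism is zero. The Weil restrictions split over $\bar{\mathbb Q}_p$, and we obtain
$$f\big((\Phi_\tau(s_\tau))_\tau\big)=0. \tag{5.1}$$
Here the $s_\tau$ are independent sets of formal coordinates at $s_0$, and each $\Phi_\tau$ is the Taylor series of the complex period map.

*Step 2: $f$ is polynomial in each $x_\tau$.* Let $(\delta_a)$ be the standard basis of $\mathbb Z^{\mathcal A}$. Give $D_a$ the degree $\delta_a$, and give $x_{\tau,b,a}$ the degree $\delta_a-\delta_b$. Then $\varphi$ and the universal filtration are homogeneous. By functoriality, every Artinian truncation of $\mathcal V$ is graded by Galois-stable subspaces.

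Choose a homogeneous basis of $\mathcal V$ lifting the decomposition $\bigoplus\theta_a$. Then each matrix entry $f$ is homogeneous. Under the homomorphism $\delta_a\mapsto w_{a,\tau}$, all the variables in $x_\tau$ have strictly positive degree. Consequently, the coefficient in $f$ of any monomial in the remaining variables is a polynomial in $x_\tau$.

*Step 3: passage to the Zariski closure.* Let $Z_\tau$ be the closed subvariety of the big cell defined by the ideal
$$\mathfrak q_\tau=\{g\in\bar{\mathbb Q}_p[x_\tau]:\ g(\Phi_\tau(s_\tau))=0\}.$$
Number the embeddings $1,\dots,n$. We claim that for each $i$,
$$f\big(g_1,\dots,g_i,\Phi_{i+1}(s_{i+1}),\dots,\Phi_n(s_n)\big)=0$$
for every finite local $R$ and all points $g_j\in Z_j(R)$ and $s_j\in S(R)$ that reduce to the base points.

For $i=0$ this is (5.1). Assume the claim for $i-1$, and fix all the arguments except the $i$-th. As $\mathfrak m_R$ is nilpotent, Step 2 shows that $f$ becomes a polynomial $F\in R[x_i]$. The claim for $i-1$, applied over the rings $R[s_i]/(s_i)^m$, gives $F(\Phi_i(s_i))=0$ in $R[\![s_i]\!]$. So $F\in R\otimes\mathfrak q_i$, and therefore $F(g_i)=0$. This proves the claim.

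By analytic continuation, the closure of $Z_\tau$ in the flag variety contains the image of the complex period map on the whole universal cover of $S(\mathbb C)$. It therefore contains the orbit of $\mathrm{Fil}_\tau$ under the Zariski closure of monodromy. In particular $\exp(\xi_\tau)\mathrm{Fil}_\tau\in Z_\tau(R)$. The case $i=n$ of the claim now gives the proposition. ∎

### 5.2. Triangular representations

**Theorem 5.2.** *The ideal $\mathfrak a_r$ kills every triangular crystalline representation $V$ with weights in $[0,r]$.*

*Proof.* Extend the coefficients to a finite extension $E_0$ of $\mathbb Q_p$, and restrict to a finite unramified $K$. We may then assume that $V$ has a full flag with graded pieces $\chi_1,\dots,\chi_k$, where $\chi_1$ is the subrepresentation. Choose $d$ and $W=\bigoplus\psi_j$ by Lemma 4.3. Enlarge $K$ and $E_0$ so that $W$ is defined over them and Lemma 4.2 applies.

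Let $(D_W,\mathrm{Fil})$ be the filtered $\varphi$-module of $W$. Let $\mathcal U$ be the group of upper triangular unipotent automorphisms of $D_W=\bigoplus_jD_{\psi_j}$.

*Step 1: for every finite unramified $K'\supset K$ and every $g\in\mathcal U(K'\otimes E_0)$, the ideal $\mathfrak a_r$ kills $V(D_W\otimes_KK',\ g\,\mathrm{Fil})$.*

Replace $K$ by $K'$ and extend the coefficients to $\bar{\mathbb Q}_p$. Let $R=\bar{\mathbb Q}_p[z]/z^k$, and let $g(z)$ be the matrix with entries $z^{j-i}g_{ij}$. It is congruent to $1$ modulo $z$.

Since $W$ is isotropic, every endomorphism of $D_{W,\tau}$ extends to an element of $\mathfrak s(P)$, and then to an element of $\mathfrak g$ by Proposition 4.4. So $\log g(z)_\tau$ extends to some $\xi_\tau\in\mathfrak g\otimes zR$. Then $(D_W\otimes R,\ g(z)\mathrm{Fil})$ is an admissible subobject of the module in Proposition 5.1. Its representation is therefore killed by $\mathfrak a_r$.

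Give $z$ degree $1$ and $D_{\psi_j}$ degree $j$. This grades the filtered $\varphi$-module $(D_W\otimes R,\ g(z)\mathrm{Fil})$. Its summand of degree $k$ is $\bigoplus_jz^{k-j}D_{\psi_j}$, which is isomorphic to $(D_W,g\,\mathrm{Fil})$. This proves Step 1.

*Step 2: approximation.* The restriction $V|_I$ is determined by its filtered isocrystal over $\breve{\mathbb Q}_p$. Isocrystals over $\breve{\mathbb Q}_p$ with $E_0$-action form a semisimple category, and $\chi_j|_I=\psi_j|_I$. Hence this filtered isocrystal is isomorphic to
$$(D_W\otimes_K\breve{\mathbb Q}_p,\ g\,\mathrm{Fil})\qquad\text{for some }g\in\mathcal U(\breve{\mathbb Q}_p\otimes E_0).$$
Write $g$ as a limit of elements $g_m\in\mathcal U(K_m\otimes E_0)$, with each $K_m$ finite and unramified. Step 1 applies to every $g_m$, and (P3) gives the result. ∎

### 5.3. Proof of Theorem 1.2

The implication (3)⇒(1) is the crystalline comparison theorem. For (3)⇒(2), note that a finite subquotient of $\mathrm H^r_{\text{ét}}(X_{\bar K},\mathbb Z_p)$ is a subquotient of its reduction modulo some $p^n$. That reduction embeds in $\mathrm H^r_{\text{ét}}(X_{\bar K},\mathbb Z/p^n)$.

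Suppose that $T$ satisfies (1) or (2). Since $K$ is unramified, $\mathrm{Ind}_K^{\mathbb Q_p}T$ satisfies the same condition over $\mathbb Q_p$. If it satisfies (3) with a scheme $X$, then $T$ satisfies (3) with $X\otimes\mathcal O_K$. So we may assume $K=\mathbb Q_p$.

By Lemma 2.2 and Theorem 3.8, $T$ is a subquotient of a lattice in a triangular crystalline representation $V$ with weights in $[0,r]$. The ideal $\mathfrak a_r$ kills $V$. For $r\ge1$ this is Theorem 5.2. For $r=0$ it holds because $V$ is unramified and $\mathfrak a_0$ is the augmentation ideal. Hence $\mathfrak a_r$ kills $T$, and Lemma 2.1 gives (3). ∎

For Corollary 1.3, a crystalline lattice has the stated property by (1)⇒(3). Conversely, the stated property implies (2), hence (1), for every $\Lambda/p^n$, and Liu's theorem applies.
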